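# Quenched homogenization of stable-driven SDEs with a general random drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $dX=b(X)\,dt+\sigma(X)\,dL$, where $L$ is rotationally invariant $\alpha$-stable noise and $b,\sigma$ are finite-range functions of an i.i.d. field. For $d>3\alpha/2$, and so for every $\alpha\in(0,2)$ when $d\ge3$, we construct the invariant density of the environment seen from the particle and prove a quenched stable limit theorem in a deterministic moving frame. We assume no reversibility, incompressibility, isotropy, ballisticity or smallness of the disorder. The same proof gives a quenched Brownian limit in $d\ge4$ for random walks in i.i.d. environments whose jumps have suitable finite-variance polynomial tails.

## 1. Introduction

### Previous results

Bensoussan, Lions and Papanicolaou [1] asked whether homogenization survives when Brownian noise is replaced by stable noise, as in

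$$dX_t=b(X_t)\,dt+\sigma(X_{t-})\,dL_t. \tag{1}$$

Franke [2] answered this for periodic coefficients and $1<\alpha<2$. The limit is stable, and the drift enters only through an invariant measure, so there is no enhancement of diffusivity. Chen, Chen, Kumagai and Wang [3] developed a general periodic theory. Both works rely on exponential ergodicity on the torus.

A random medium offers no such compactness. Moreover, for $\alpha>1$ the rescaled drift $\varepsilon^{1-\alpha}b(x/\varepsilon)$ diverges. The known theorems avoid these difficulties through special structure:

- reversibility (Rhodes–Vargas [4], Chen–Chen–Kumagai–Wang [5]);
- absence of drift (Schwab [6], and [7], where balance can be dropped when $\alpha<1$);
- a divergence-free drift (Chen–Yin [8], and Chen–Wang–Yin [9] for finite-variance jumps).

For a generic short-range drift, Fogedby's one-loop computation [10] predicts that weak disorder is irrelevant when $d>2\alpha-2$. I know of no proof of a stable limit theorem for such drifts when $\alpha>1$, even for weak disorder.

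The Brownian and nearest-neighbour problems are also open in general. Outside the structured classes above, limit theorems or invariant densities are known for small isotropic disorder [11, 12], under ballisticity conditions [13, 14], and in special models [15, 16]. Recent preprints [17] announce the directional zero–one law and the ballisticity conjecture. Those statements do not address fluctuations in the non-ballistic case.

### New results

Let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be i.i.d. with values in a standard Borel space. Denote its law on $\Omega$ by $\mathbb P$, and put $(\theta_z\omega)_y=\omega_{y+z}$. Fix an integer $\ell\ge1$ and let $B_z=\{x:|x-z|_\infty\le\ell\}$. A measurable function $g(x,\omega)$ is

- *stationary* if $g(x+z,\omega)=g(x,\theta_z\omega)$ for all $z\in\mathbb Z^d$;
- *local* if $g(x,\cdot)$ depends only on those $\omega_z$ with $x\in B_z$.

Let $\square=[0,1)^d$. Stationary functions are identified with functions on $\square\times\Omega$, which carries the measure $\bar{\mathbb P}=\text{uniform}\otimes\mathbb P$. The *environment process* is the Markov process $(X_t-\lfloor X_t\rfloor,\theta_{\lfloor X_t\rfloor}\omega)$. The noise is normalized by $Ee^{i\xi\cdot L_t}=e^{-t|\xi|^\alpha}$.

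**Theorem 1.** *Let $0<\alpha<2$ and $d>3\alpha/2$. Let $b,\sigma$ be stationary and local. Assume that $b,\sigma,\sigma^{-1}$ are bounded and that $b,\sigma$ are Lipschitz in $x$, uniformly in $\omega$.*

**(a)** *The environment process of (1) has a unique invariant probability $Q\ll\bar{\mathbb P}$. It is ergodic, and its density $\rho$ satisfies $\rho,1/\rho\in L^p(\bar{\mathbb P})$ for all $p<\infty$.*

*Put $v=Q(b)$. For $\mathbb P$-almost every $\omega$ and every starting point, the following hold.*

**(b)** *As $n\to\infty$, $n^{-1/\alpha}(X_{nt}-ntv)$ converges in law, in the Skorokhod topology, to the stable Lévy process $X^*$ with*
$$Ee^{i\xi\cdot X_t^*}=\exp\big(-t\,Q(|\sigma^{\mathsf T}\xi|^\alpha)\big).$$
*If $\alpha>1$, then $X_t/t\to v$ almost surely.*

**(c)** *The process $n^{-1/2}\int_0^{nt}(b(X_s)-v)\,ds$ converges in law to a Brownian motion with a deterministic, possibly degenerate, covariance.*

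Thus Franke's conclusion holds in random media with disorder of any strength. Part (c) shows that the enhancement missing from the limit appears at the lower order $\sqrt n$.

**Theorem 2.** *Let $d\ge4$ and $2<\alpha<2d/3$. Let $X$ be the walk on $\mathbb Z^d$ that jumps from $x$ to $x+y$ at rate $\omega_x(y)$. Assume that the $\omega_x$ are i.i.d. and that, for some constant $\Lambda$,*
$$\Lambda^{-1}|y|^{-d-\alpha}\le\omega_x(y)\le\Lambda|y|^{-d-\alpha},\qquad y\ne0.$$
*Then the conclusion of Theorem 1(a) holds, and $X_t/t$ converges almost surely to a deterministic $v$. For $\mathbb P$-almost every $\omega$, $n^{-1/2}(X_{nt}-ntv)$ converges in law to a Brownian motion with a deterministic, positive definite covariance.*

For example, take any bounded i.i.d. nearest-neighbour rates in $d\ge4$ and add jumps at rate $\lambda|y|^{-d-\alpha}$. The quenched invariance principle then holds for every $\lambda>0$, however small.

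**Scope.** I do not claim that $d>3\alpha/2$ is sharp. The case $d=2$, $\alpha\ge4/3$ is not covered, nor is $\lambda=0$ in the example.

### Method

We treat the particle as a randomized algorithm that queries the environment. Suppose it starts uniformly in a box of side $r$ and runs for time $T$. By stationarity alone, it queries any given site with probability $O(T/r^d)$. By a martingale estimate, the total influence of all sites on a bounded quenched average is $O(\sqrt T)$.

The inequality of O'Donnell, Saks, Schramm and Servedio [18] then gives concentration when $r^d\gg T^{3/2}$. A long jump supplies the uniform start after time $r^\alpha$, so we also need $r^\alpha\ll T$. These requirements are compatible when $d>3\alpha/2$.

The $\sqrt T$ bound is analogous to an inequality of O'Donnell and Servedio [19]. We also use Kozlov's ergodicity argument [20], the splitting technique of Athreya–Ney and Nummelin, and the resolvent martingale approximation of Maxwell–Woodroofe [21] and Derriennic–Lin [22].

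## 2. A general theorem

Let $\mathbb X$ be $\mathbb R^d$ or $\mathbb Z^d$, with Lebesgue or counting measure $m$. All spatial sets are intersected with $\mathbb X$. A *cell* is a set $z+\square$ with $z\in\mathbb Z^d$. Put $J(x)=(1+|x|)^{-d-\alpha}$.

For each $\omega$, let $P_x^\omega$ be the laws of a conservative càdlàg strong Markov process on $\mathbb X$, measurable in $(x,\omega)$, with semigroup $P_t=P^\omega_t$. We assume:

- **(A1)** The law of $X+z$ under $P_x^{\theta_z\omega}$ is $P^\omega_{x+z}$.
- **(A2)** For open $O$, the law of $X$ stopped on leaving $O$ depends only on those $\omega_z$ with $B_z\cap O\neq\emptyset$.
- **(A3)** For $t\in[\frac12,1]$, $P_t$ has a density with $cJ(x-y)\le p_t(x,y)\le CJ(x-y)$, uniformly in $\omega$.

For (1), properties (A1) and (A2) follow from pathwise uniqueness. Menozzi and Zhang [23, Theorem 1.1(i)] prove, for all $\alpha\in(0,2)$ and under weaker hypotheses than ours, that
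$$p_t(x,y)\asymp t\,(t^{1/\alpha}+|\vartheta_t(x)-y|)^{-d-\alpha},\qquad 0<t\le1.$$
Here $\vartheta_t$ is the flow of a mollification of $b$, and the constants depend only on $d,\alpha$ and the coefficient bounds. Since $|\vartheta_t(x)-x|\le\|b\|_\infty$, this gives (A3).

For the walk of Theorem 2, (A1) and (A2) are clear. For a large constant $a$ we have $P_t=e^{-at}\sum_k(at)^kR^k/k!$, where $R(x,y)\asymp J(x-y)$. The bound $J*J\le CJ$ gives (A3).

**Notation.** Write $\langle\cdot\rangle$ for expectation under $\bar{\mathbb P}$. For $T\ge1$, let $\tau$ be an independent exponential time of mean $T$, and put
$$G_Th(x)=E_x^\omega\int_0^\tau h(X_t)\,dt,\qquad K_Th(x)=T^{-1}G_Th(x)=E_x^\omega h(X_\tau).$$
Measures are written to the left of kernels, and a density $a$ is identified with the measure $a\,m$.

Let $\mathbf P$ and $\mathbf P_Q$ be the joint laws of environment and path when $(X_0,\omega)$ has law $\bar{\mathbb P}$ and $Q$ respectively. We write
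$$Z_T\prec T^\beta\quad\text{if}\quad \|Z_T\|_{L^p(\mathbf P)}\le C_{p,\varepsilon}T^{\beta+\varepsilon}\ \text{ for all }p<\infty,\ \varepsilon>0,\ T\ge1 .$$
Constants never depend on $T$ or $\omega$.

**Theorem 3.** *Assume (A1)–(A3) and $0<\alpha<2d/3$. Put $\kappa=\dfrac{2d-3\alpha}{4(d+\alpha)}\in(0,\tfrac12)$.*

**(a)** *The conclusion of Theorem 1(a) holds.*

**(b)** *Let $g$ be bounded, local and stationary, with $Q(g)=0$. Put $\varphi_T=G_Tg$ and $A_t=\int_0^tg(X_s)\,ds$. Then $\varphi_T\prec T^{1/2-\kappa}$ and $A_t\prec t^{1/2}$.*

**(c)** *Under $\mathbf P_Q$ there is a square-integrable martingale $(M_n)$ with stationary ergodic increments such that $A_n-M_n=O(n^{1/2-\kappa+\varepsilon})$ almost surely, for every $\varepsilon>0$.*

We begin with three elementary facts.

**Lemma 4.**

1. *If $I$ is a union of cells and $0\le t\le1$, then $P_t1_I\le CP_11_I$.*
2. *For $t\ge1$, $p_t(x,y)\le Ct^CJ(x-y)$.*
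3. *Let $R$ be a nonnegative kernel, covariant as in (A1), and let $a,g\ge0$ be stationary. Then $\mathbb E\int a\,R(1_\square g)\,dm=\langle a\,Rg\rangle$. In particular, $\mathbb E\,mG_T1_I=Tm(I)$ for every union of cells $I$.*

*Proof.* (1) For $t\ge\frac12$, use (A3). For $t\le\frac12$, use $P_{1-t}1_I\ge c1_I$.

(2) Let $k=\lceil t\rceil$, and let $p^{(j)}$ be the $j$-fold convolution of $p_{t/k}$. The number
$$H=1\vee\max_{1\le j\le k}\sup_y\int p^{(j)}(x,y)\,m(dx)$$
is finite by (A3). A path from $x$ to $y$ with at most $k$ steps has a step of length at least $|x-y|/k$. Bounding the density of that step gives
$$p^{(j)}(x,y)\le C\min\{1,\ Hk^{1+d+\alpha}J(x-y)\},\qquad j\le k.$$
Integrating in $x$ gives $H\le Ca^d+CHk^{1+d+\alpha}a^{-\alpha}$ for all $a\ge1$. Choose $a$ so that the last term is at most $H/2$. Then $H\le Ck^C$.

(3) Split the integral into cells and translate each one to $\square$. ∎

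## 3. The concentration inequality

Let $\omega^z$ be $\omega$ with coordinate $z$ resampled independently.

An *algorithm* queries distinct coordinates of $\omega$ one at a time and stops almost surely. Its choices and its output depend only on the answers received and on independent auxiliary randomness. The following is the two-function inequality of [18], with its proof.

**Lemma 5.** *If $Y$ is the bounded output of an algorithm and $f(\omega)$ is bounded, then*
$$|\mathrm{Cov}(Y,f)|\le\|Y\|_\infty\sum_z\Pr(z\text{ is queried})\ \mathbb E|f(\omega)-f(\omega^z)|.$$

*Proof.* Let $z_1,\dots,z_n$ be the queries. Form $\omega^{(k)}$ from $\omega$ by replacing the coordinates $z_1,\dots,z_k$ with those of an independent copy.

Given the auxiliary randomness and all the answers, $\omega^{(n)}$ has law $\mathbb P$. Hence
$$\mathrm{Cov}(Y,f)=E\big[Y\big(f(\omega^{(0)})-f(\omega^{(n)})\big)\big].$$
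The event $\{k\le n,\ z_k=z\}$ is determined by the auxiliary randomness and the first $k-1$ answers. Given these data, on that event, $(\omega^{(k-1)},\omega^{(k)})$ has the law of $(\omega,\omega^z)$. Telescope and sum over $k$ and $z$. ∎

For the rest of this section, fix a deterministic probability measure $\mu$ on $\mathbb X$, a union of cells $I$ (possibly all of $\mathbb X$), a local function $h$ with $|h|\le1_I$, and $q\in(1,2]$. Put
$$F=\int_0^\tau h(X_t)\,dt,\qquad f(\omega)=\mu G_Th,\qquad D(\omega)=\mu G_T1_I+\sqrt T\,\big(E_\mu^\omega|F|^q\big)^{1/q}.$$

**Lemma 6 (total influence).** *There are measurable functions $D_z(\omega)$ with $\sum_zD_z\le C_qD$ such that $|f(\omega')-f(\omega)|\le D_z(\omega)$ whenever $\omega'$ and $\omega$ differ only at $z$.*

*Proof.* Primes denote objects in the environment $\omega'$. Put
$$u=G_Th,\qquad w=u'-u,\qquad \Gamma(y)=P_11_I(y)+E_y^\omega|u(X_1)-u(y)|.$$

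*Step 1: changing one site.* Let $H$ be the entrance time of $B_z$, and let $\psi(x)=E_x^\omega e^{-H/T}$. By (A2), the path up to time $H$ has the same law in both environments. Also $h=h'$ outside $B_z$. The strong Markov property therefore gives
$$|w|\le W\psi,\qquad W:=\sup_{B_z}|w|<\infty.$$

Put
$$e_z=\int J(y-z)\big(1-e^{-1/T}\psi(y)\big)\,m(dy)>0.$$
For $x\in B_z$, both $P_1(x,\cdot)$ and $P_1'(x,\cdot)$ are comparable to $J(\cdot-z)m$. Hence
$$1-e^{-1/T}P_1\psi(x)\asymp e_z\asymp1-e^{-1/T}P_1'\psi(x),\qquad x\in B_z. \tag{2}$$

The Markov property at time 1 gives
$$w=\int_0^1e^{-t/T}(P_t'h'-P_th)\,dt+e^{-1/T}(P_1'-P_1)u+e^{-1/T}P_1'w .$$
Evaluate this at $x\in B_z$, and take any $y\in B_z$. By Lemma 4(1) and comparability, the first term is at most $CP_11_I(y)$ in absolute value. In the second term we may replace $u$ by $u-u(y)$, which bounds it by $CE_y^\omega|u(X_1)-u(y)|$. Using (2) for the third term, we obtain
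$$W\le C\inf_{B_z}\Gamma+(1-ce_z)W,\qquad\text{so}\qquad W\le\frac C{e_z}\inf_{B_z}\Gamma .$$

Next put $\gamma=G_T1_{B_z}$ and $\gamma_*=\inf_{B_z}\gamma$. The strong Markov property gives $\gamma\ge\gamma_*\psi$. On $B_z$, (A3) and (2) give
$$\gamma\ge c+e^{-1/T}P_1\gamma\ge c+(1-Ce_z)\gamma_* .$$
Thus $1/e_z\le C\gamma_*$. Combining these bounds,
$$|w|\le C\gamma\inf_{B_z}\Gamma\le C\,G_T(1_{B_z}\Gamma).$$
We take $D_z=C\mu G_T(1_{B_z}\Gamma)$. The sets $B_z$ have bounded overlap, so $\sum_zD_z\le C\mu G_T\Gamma$.

*Step 2: summing over sites.* We have $G_TP_11_I\le e\,G_T1_I$. The remaining part of $\mu G_T\Gamma$ is at most
$$e\int_0^\infty E_\mu^\omega\big[1_{\tau>t+1}|u(X_{t+1})-u(X_t)|\big]\,dt. \tag{3}$$

The process $Z_t=\int_0^{t\wedge\tau}h(X_s)\,ds+1_{\tau>t}u(X_t)$ is the martingale of conditional expectations of $F$. On $\{\tau>t+1\}$,
$$|u(X_{t+1})-u(X_t)|\le|Z_{t+1}-Z_t|+\int_t^{t+1}1_I(X_s)\,ds.$$
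The last term contributes at most $e\,\mu G_T1_I$ to (3).

For $s\in[0,1)$, Cauchy–Schwarz gives
$$\sum_{k\ge0}1_{\tau>s+k+1}|Z_{s+k+1}-Z_{s+k}|\le\sqrt\tau\,\Big(\sum_{k\ge0}|Z_{s+k+1}-Z_{s+k}|^2\Big)^{1/2}.$$
By the inequalities of Hölder and Burkholder, the expectation is at most $C_q\sqrt T(E_\mu^\omega|F|^q)^{1/q}$. Integrating over $s$ completes the proof. ∎

**Proposition 7.** *Suppose $\mu\le m/V$. Let $Y$ be either $F$ or $Th(X_\tau)$. For every even $p\ge2$ and every $K>0$,*
$$\|f-\mathbb Ef\|_p\le C_{p,q}\Big(\frac{KT}V\|D\|_p\Big)^{1/2}+2\|Y1_{|Y|>K}\|_p .$$
*The norms refer to the joint law with $\omega\sim\mathbb P$ and $X_0\sim\mu$.*

*Proof.* We first produce $Y$ by an algorithm. Sample $X_0$ and $\tau$. Let $\zeta_0=0$, and let $\zeta_{j+1}$ be the first exit time after $\zeta_j$ from the open unit ball around $X_{\zeta_j}$.

At stage $j$, query every unqueried $z$ for which $B_z$ meets that ball. By (A2) and the strong Markov property, the path on $[\zeta_j,\zeta_{j+1}]$ can then be sampled from the answers and fresh randomness. Stop when $\zeta_{j+1}>\tau$. Since paths are càdlàg, this takes finitely many stages. Since $h$ is local, the algorithm determines $Y$.

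If $z$ is queried, then $X$ enters $\{|x-z|_\infty\le\ell+1\}$ by time $\tau$. On this set $G_T1_{z+\square}\ge c$, by (A3). The strong Markov property and Lemma 4(3) give
$$\Pr(z\text{ is queried})\le C\,\mathbb E\,\mu G_T1_{z+\square}\le CT/V .$$

Put $\bar f=f-\mathbb Ef$. Since $E[Y\mid\omega]=f$, we have $\|\bar f\|_p^p=\mathrm{Cov}(Y,\bar f^{p-1})$. The pair $(\omega,\omega^z)$ is exchangeable. Restricting to $|\bar f(\omega)|\ge|\bar f(\omega^z)|$ and applying the mean value theorem gives
$$\mathbb E|\bar f(\omega)^{p-1}-\bar f(\omega^z)^{p-1}|\le2(p-1)\,\mathbb E\big[|\bar f|^{p-2}D_z\big].$$

Apply Lemma 5 to $Y1_{|Y|\le K}$, and Hölder's inequality to the remainder. With Lemma 6, this yields
$$\|\bar f\|_p^p\le C_{p,q}\frac{KT}V\|D\|_p\|\bar f\|_p^{p-2}+2\|Y1_{|Y|>K}\|_p\|\bar f\|_p^{p-1}.$$
Divide by $\|\bar f\|_p^{p-2}$ and solve the quadratic inequality. ∎

## 4. The invariant density

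Given $T\ge1$, put $r=\lceil T^{5/(2(d+\alpha))}\rceil$. Then
$$T^{3/2}r^{-d}\asymp T^{-2\kappa}\asymp r^\alpha/T. \tag{4}$$
Let $U(x,\cdot)$ be the uniform distribution on $\lfloor x\rfloor+[0,r)^d$. By (A3), we can split
$$P_1=\delta U+N,\qquad\delta=cr^{-\alpha}\le\tfrac12,\qquad N\ge0,\qquad N1=1-\delta. \tag{5}$$
Both $U$ and $N$ are covariant.

Let $\rho_S$ be the density of $mK_SP_1$. It is stationary, and $\langle\rho_S\rangle=1$. It satisfies
$$\rho_S=s_S+e^{-1/S}\rho_SP_1,\qquad s_S=S^{-1}\int_0^1e^{-t/S}\,mP_{t+1}\,dt\asymp S^{-1}. \tag{6}$$
Together with Lemma 4(2), this gives the deterministic bounds
$$c/S\le\rho_S\le CS^C. \tag{7}$$

**Lemma 8.** *For $S\in\{T,2T\}$, we have $\rho_SU-1\prec T^{-\kappa}$.*

*Proof.* On $\square$, the density $\rho_SU$ equals $r^{-d}\int_I\rho_S\,dm$, where $I=[1-r,1)^d$. Put $\Phi=r^{-d}mK_S1_I$. Splitting the time integral at 1 and using Lemma 4(1) gives
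$$\Phi=e^{-1/S}\rho_SU+O(1/T).$$
Also $\mathbb E\Phi=1$, by Lemma 4(3). So it suffices to prove $\Phi-\mathbb E\Phi\prec T^{-\kappa}$.

By Lemma 4(1) and (2),
$$K_S1_I(x)\le CK_SP_11_I(x)\le CT^C\int_IJ(x-y)\,m(dy).$$
Let $\mu$ be uniform on $[-\lceil T^n\rceil,\lceil T^n\rceil)^d$, and let $V$ be the volume of this cube. For a sufficiently large fixed $n$, the last bound gives, deterministically,
$$\Phi=\Phi_0+O(1/T),\qquad\Phi_0=Vr^{-d}w,\qquad w=\mu K_S1_I\in[0,1].$$

Apply Proposition 7 at time scale $S$, with $h=1_I$, $Y=S1_I(X_\tau)$ and $K=S$. Here
$$E_\mu^\omega F=Sw,\qquad E_\mu^\omega F^2=2\mu G_S(1_IG_S1_I)\le2S^2w.$$
Interpolation gives $E_\mu^\omega F^q\le2S^qw$, so $D\le CT^{3/2}w^{1/q}$. The proposition yields
$$\|w-\mathbb Ew\|_p^2\le CT^{3/2}V^{-1}\|w\|_p^{1/q}.$$
Multiply by $(Vr^{-d})^2$ and use $\mathbb E\Phi_0\le1$:
$$\|\Phi_0-\mathbb E\Phi_0\|_p^2\le CT^{3/2}r^{-d}\,(Vr^{-d})^{1-1/q}\,\big(1+\|\Phi_0-\mathbb E\Phi_0\|_p\big).$$
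For $q$ close to 1, we have $(Vr^{-d})^{1-1/q}\le CT^\varepsilon$. The lemma now follows from (4). ∎

**Proof of Theorem 3(a).** We compare both $\rho_T$ and $\rho_{2T}$ with the single density
$$\pi=\sum_{k\ge0}\delta\,mN^k.$$
By Lemma 4(3), $\langle aN^k\rangle=(1-\delta)^k\langle a\rangle$ for stationary $a\ge0$. In particular, $\langle\pi\rangle=1$.

Let $S\in\{T,2T\}$. Insert (5) into (6) and iterate. The remainder tends to zero in $L^1$, so
$$\rho_S=\sum_{k\ge0}\delta\,a_kN^k,\qquad a_k=e^{-k/S}\big(s_S/\delta+e^{-1/S}\rho_SU\big).$$
We have
$$|a_k-1|\le\frac{k+1}T+\frac C{\delta T}+|\rho_SU-1|.$$
By (4) and Lemma 8, for every $p\ge1$,
$$\sum_k\delta(1-\delta)^k\langle|a_k-1|^p\rangle\le C_pT^{-3\kappa p/4}.$$

Put $\eta=T^{-\kappa/2}$. Since $N$ is nonnegative,
$$|\rho_S-\pi|\le\eta\pi+R_S,\qquad R_S=\sum_k\delta\,(|a_k-1|-\eta)_+N^k. \tag{8}$$
The inequality $(x-\eta)_+\le\eta^{1-p}x^p$ shows that $\langle R_S\rangle\le C_nT^{-n}$ for every $n$.

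*Existence.* By (8), $\langle|\rho_{2T}-\rho_T|\rangle\le CT^{-\kappa/2}$. Hence $\rho_{2^j}$ converges in $L^1$ and almost surely to a probability density $\rho$. For bounded stationary $g$,
$$\langle\rho_Tg\rangle=\langle K_TP_1g\rangle,\qquad |K_T(P_tg-g)|\le2t\|g\|_\infty/T.$$
Therefore $Q=\rho\,\bar{\mathbb P}$ is invariant.

*Moments.* Outside an event of probability at most $C_nT^{-n}$, both $R_T$ and $R_{2T}$ are at most $T^{-2}$. For large $T$, (7) and (8) then give $\pi\ge c/T$, and hence
$$|\rho_{2T}/\rho_T-1|\le CT^{-\kappa/2}.$$
Take a union bound over the scales $T,2T,4T,\dots$. For large dyadic $T$, with probability at least $1-C_nT^{-n}$,
$$c/T\le\tfrac12\rho_T\le\rho\le2\rho_T\le CT^C.$$
Since $n$ is arbitrary, $\rho$ and $1/\rho$ have all moments.

*Ergodicity and uniqueness.* Suppose a stationary indicator $g$ satisfies $P_1g=g$ $Q$-almost everywhere, and hence $\bar{\mathbb P}$-almost everywhere. Since $p_1>0$, the function $g(\cdot,\omega)$ is $m$-almost everywhere constant for almost every $\omega$. This constant is shift-invariant, so it is deterministic. Thus $Q$ is ergodic, even for the time-one chain. Any invariant probability absolutely continuous with respect to the ergodic measure $Q$ equals $Q$. ∎

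## 5. The corrector

By Theorem 3(a) and Hölder's inequality, the relation $\prec$ is unchanged when $\mathbf P$ is replaced by $\mathbf P_Q$. We use concentration under $\mathbf P$ and time-stationarity under $\mathbf P_Q$.

Let $g$ be as in Theorem 3(b), normalized so that $|g|\le1$. Then $Q(\varphi_T)=0$. By the resolvent equation,
$$M_t^T=A_t+\varphi_T(X_t)-\varphi_T(X_0)-\frac1T\int_0^t\varphi_T(X_s)\,ds \tag{9}$$
is a martingale. We improve the trivial bound $A_t\prec t$ by alternating two lemmas.

**Lemma 9.** *If $\beta\in[\frac12,1]$ and $A_t\prec t^\beta$, then $\varphi_T\prec T^{\beta-\kappa}$.*

*Proof.* Conditioning on $\tau$ gives $A_\tau\prec T^\beta$. Jensen's inequality then gives $\varphi_T\prec T^\beta$.

*Step 1: box averages.* Let $\mu$ be uniform on $[0,r)^d$, so that $U\varphi_T=\mu\varphi_T$ on $\square$. When $X_0\sim\mu$ and $\omega\sim\mathbb P$, the environment process starts from $\bar{\mathbb P}$.

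Apply Proposition 7 with
$$h=g,\quad I=\mathbb X,\quad q=2,\quad V=r^d,\quad Y=A_\tau,\quad K=T^{\beta+\varepsilon}.$$
Since $\beta\ge\frac12$, we have $D\prec T^{1/2+\beta}$. The truncation term is smaller than every power of $T$, because $A_\tau\prec T^\beta$. Writing $c_T=\mathbb E\,\mu\varphi_T$ and using (4), we obtain
$$U\varphi_T-c_T\prec T^{\beta-\kappa}. \tag{10}$$

*Step 2: removing the average.* Using independent uniform variables, mark the step from $X_{n-1}=x$ to $X_n=y$ with probability $\delta U(x,y)/p_1(x,y)$, where $U(x,y)$ is the density of $U$. Let $\nu$ be the first marked step.

By (5), $\nu$ is geometric with parameter $\delta$. Given $\nu=n$ and the path up to time $n-1$, the position $X_n$ has law $U(X_{n-1},\cdot)$.

The process $(M_n^T)$ remains a martingale when the marks are added to the filtration, and its increments are bounded for fixed $T$. Optional stopping gives
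$$\varphi_T(x)-c_T=E_x^\omega\Big[A_\nu-\frac1T\int_0^\nu\varphi_T(X_s)\,ds+(U\varphi_T-c_T)(X_{\nu-1})\Big]. \tag{11}$$

The time $\nu$ is not independent of the path. However, if $\|Z_n\|_{2p}\le Bn^a$ for all $n$, with $a\ge0$, then Cauchy–Schwarz gives
$$\|Z_\nu\|_p\le\Big(\sum_n\|Z_n\|_{2p}^p\Pr(\nu=n)^{1/2}\Big)^{1/p}\le CB\,\delta^{-a-1/(2p)}.$$
The factor $\delta^{-1/(2p)}$ is absorbed in $\prec$ by taking $p$ large.

Apply this under $\mathbf P_Q$ to the three terms in (11), recalling that $\delta^{-1}\asymp T^{1-2\kappa}$. By the hypothesis, stationarity and (10), the terms are respectively
$$\prec T^{(1-2\kappa)\beta},\qquad\prec T^{\beta-2\kappa},\qquad\prec T^{\beta-\kappa}.$$
Since $\beta\ge\frac12$, we get $\varphi_T-c_T\prec T^{\beta-\kappa}$. Finally, $c_T=-Q(\varphi_T-c_T)$ satisfies the same bound. ∎

**Lemma 10.** *If $a>0$ and $\varphi_T\prec T^a$, then $A_t\prec t^{\max(a,1/2)}$.*

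*Proof.* Work under $\mathbf P_Q$, and choose $j$ with $2^j\le t<2^{j+1}$. By (9), $A_t-M_t^{2^j}\prec t^a$.

In $M^{2S}-M^S$ the term $A$ cancels. So the increments of this martingale over intervals of length at most $S$ are $\prec S^a$, uniformly in the interval. For $S\le t$ and $p\ge2$, Burkholder's inequality on blocks of length $S$ gives
$$\|M_t^{2S}-M_t^S\|_p\le C(t/S)^{1/2}S^{a+\varepsilon}.$$
The martingale $M^1$ has bounded increments on unit intervals, so $\|M^1_t\|_p\le C\sqrt t$. Sum over $S=1,2,4,\dots,2^{j-1}$. ∎

**Proof of Theorem 3(b).** Together, the two lemmas replace the exponent $\beta$ by $\max(\beta-\kappa,\frac12)$. Starting from $\beta=1$, we reach $\beta=\frac12$ in finitely many steps. One more application of Lemma 9 gives $\varphi_T\prec T^{1/2-\kappa}$. ∎

**Proof of Theorem 3(c).** Under $\mathbf P_Q$, the unit increments of $M^{2S}-M^S$ are stationary and orthogonal. For dyadic $S$ and integer $n$,
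$$\|M_n^{2S}-M_n^S\|_2=(n/S)^{1/2}\|M_S^{2S}-M_S^S\|_2\le C\sqrt n\,S^{-\kappa+\varepsilon}.$$
Thus $M_n=\lim_jM_n^{2^j}$ exists in $L^2$. It is a martingale whose $n$th increment is a fixed functional of the environment process on $[n-1,n]$.

For dyadic $T$, summing the last bound gives $\|M_T-M_T^T\|_2\le CT^{1/2-\kappa+\varepsilon}$. Also, (9) and part (b) give
$$\max_{n\le T}|A_n-M_n^T|\prec T^{1/2-\kappa},$$
since a maximum over $T$ terms costs only a factor $T^{1/p}$ in $L^p$. By Doob's inequality,
$$\Big\|\max_{n\le T}|A_n-M_n|\Big\|_2\le CT^{1/2-\kappa+\varepsilon}.$$
Borel–Cantelli along dyadic $T$ finishes the proof. ∎

## 6. Proofs of Theorems 1 and 2

The assertions about $Q$ are Theorem 3(a).

It suffices to prove the limit theorems for $Q$-almost every $(X_0,\omega)$. By equivalence of measures and (A1), they then hold for almost every $\omega$ and $m$-almost every starting point. Since $X_1$ has a density, the Markov property at time 1 extends them to every starting point. The initial segment and the time shift vanish under scaling.

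We use the martingale functional central limit theorem in the following way. Suppose that a square-integrable martingale has its $n$th increment given by a fixed translation-covariant functional of $\omega$ and the path on $[n-1,n]$. Its conditional covariances and conditional Lindeberg terms are then functions of the environment process at time $n-1$. The ergodic theorem verifies the hypotheses of the limit theorem almost surely. So the invariance principle holds under $P_x^\omega$ for $Q$-almost every $(x,\omega)$, and the limiting covariance is that of one increment under $\mathbf P_Q$.

**Proof of Theorem 1.** Apply Theorem 3 to the components of $g=b-v$. Part (c) follows from Theorem 3(c), the preceding paragraph and the boundedness of $g$.

By Theorem 3(b) and Borel–Cantelli, $A_t=O(t^{1/2+\varepsilon})$ almost surely. Since $1/\alpha>1/2$, the term $A_t$ is negligible on the stable scale in
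$$X_t-X_0-vt=A_t+\int_0^t\sigma(X_{s-})\,dL_s .$$

We treat the stochastic integral as Franke does, using [24, Theorem VIII.2.17]. That theorem gives convergence in law of semimartingales to a Lévy process provided that the following converge in probability: the first characteristics, locally uniformly in time; the modified second characteristics, at each time; and the integrals against the third characteristics of bounded continuous functions vanishing near zero, at each time.

Let $\Pi$ be the Lévy measure of $L$, and fix an odd continuous truncation function. The process $n^{-1/\alpha}\int_0^{nt}\sigma(X_{s-})\,dL_s$ has zero first characteristic and no continuous martingale part.

Let $f$ be bounded and continuous, with $f(y)=O(|y|^2)$ at zero. By scaling, its integral against the third characteristic up to time $t$ is
$$\frac1n\int_0^{nt}\Psi_f(\sigma(X_s))\,ds,\qquad\Psi_f(a)=\int f(ay)\,\Pi(dy).$$
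The function $\Psi_f$ is continuous. By the ergodic theorem, the empirical law of $\sigma(X_s)$ converges almost surely to the law of $\sigma$ under $Q$. Hence the display converges to $t\,Q(\Psi_f(\sigma))$, simultaneously for all such $f$.

This gives convergence of the modified second and the third characteristics to those of $X^*$, which proves the stable limit.

If $\alpha>1$, fix $q\in(1,\alpha)$. The stochastic integral is a martingale whose unit increments are bounded in $L^q$. The martingale strong law and Doob's inequality show that it is $o(t)$ almost surely. Thus $X_t/t\to v$. ∎

**Proof of Theorem 2.** Put $b(x)=\sum_yy\,\omega_x(y)$ and $v=Q(b)$. Since $\alpha>2$,
$$\widetilde M_t=X_t-X_0-\int_0^tb(X_s)\,ds$$
is a square-integrable martingale. Theorem 3(c), applied to $g=b-v$, gives
$$X_n-X_0-vn=\widetilde M_n+M_n+o(\sqrt n)\quad\text{almost surely}.$$
The variables $\sup_{t\in[n,n+1]}|X_t-X_n|$ are stationary and square-integrable, so they are $o(\sqrt n)$ almost surely. The law of large numbers and the quenched invariance principle follow. The covariance is that of $\Delta=\widetilde M_1+M_1$ under $\mathbf P_Q$.

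It remains to prove nondegeneracy. Here $X_0=0$. By (9) and Theorem 3(b), along dyadic $T$,
$$\Delta=\lim_{T\to\infty}\big(X_1-v+\varphi_T(X_1)-\varphi_T(0)\big)\quad\text{in }L^2(\mathbf P_Q).$$
Suppose $\xi\cdot\Delta=0$ almost surely. Since $p_1(0,y)\ge cJ(y)$, for each $y\in\mathbb Z^d$ we have
$$\xi\cdot\big(y-v+\varphi_T(y)-\varphi_T(0)\big)\to0\quad\text{in }L^2(Q).$$
Because $1/\rho\in L^1(\mathbb P)$, this convergence also holds in $L^1(\mathbb P)$. Stationarity gives $\mathbb E\varphi_T(y)=\mathbb E\varphi_T(0)$. Hence $\xi\cdot(y-v)=0$ for every $y\in\mathbb Z^d$, which forces $\xi=0$. ∎
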